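\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=cyan]{hyperref}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Prism}{\mathbf{\Delta}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
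\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title{Breuil--Kisin cohomology over truncated discrete valuation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bhatt, Morrow and Scholze attach Breuil--Kisin modules to proper smooth formal schemes over the ring of integers $\calO_K$ of a $p$-adic field. We show that, modulo $p^n$ and in dimension $d$, this cohomology theory and its comparison isomorphisms exist already for proper smooth schemes over $\calO_K/\varpi^m$, liftable or not, provided that
\[
\frac me> n+s+\frac{d}{p^s(p-1)},\qquad s=\lfloor \log_p d\rfloor .
\]
Here $e$ is the ramification index. The bound is optimal for all $p$, $e$, $n$ and $d$. Whenever it fails, we construct, after an extension of the residue field, two smooth projective $d$-folds that agree modulo $\varpi^m$ and have non-isomorphic Breuil--Kisin and \'etale cohomology modulo $p^n$.
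\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The input of Breuil--Kisin cohomology is a proper smooth formal scheme over the ring of integers of a $p$-adic field. Modulo $p^n$, a finite thickening of the special fibre is enough, whether or not it extends any further. In this paper we find the exact order of thickening that is required.

\subsection{Breuil--Kisin modules modulo $p^n$}

Let $K$ be a complete discretely valued extension of $\Q_p$ with perfect residue field $k$ and ramification index $e$. Fix a uniformizer $\varpi$ with Eisenstein polynomial $E$, a completed algebraic closure $C$, and a system $\varpi^\flat$ of $p$-power roots of $\varpi$, generating a field $K_\infty$. Put $\fS=W(k)[[z]]$ with $\varphi(z)=z^p$, and let $\mu=[\epsilon]-1\in A_{\inf}=W(\calO_C^\flat)$ be as usual. There are maps
\[
\fS\to A_{\inf},\qquad \theta:\fS\to\calO_K,\qquad \fS\to W(k)
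\]
which restrict to the Frobenius on $W(k)$ and send $z$ to $[\varpi^\flat]^p$, $\varpi^p$ and $0$ respectively. By \cite[Theorem 1.2]{BMS2}, a proper smooth formal scheme $\fX/\calO_K$ has a perfect complex $R\Gamma_\fS(\fX)$ with Frobenius, whose base changes to $A_{\inf}[\frac1\mu]$, $\calO_K$ and $W(k)$ give \'etale, de Rham and crystalline cohomology.

Throughout, $m,n,d$ are positive integers, $\calO_m=\calO_K/\varpi^m$, and
\[
b(n,d)=n+s+\frac{d}{p^s(p-1)},\qquad\text{where } p^s\le d<p^{s+1}.
\]

\begin{theorem}\label{thm:main}
Assume $m>e\,b(n,d)$. To each proper smooth $\calO_m$-scheme $X$ of dimension at most $d$ one can functorially attach a perfect complex $R\Gamma_{\fS,n}(X)$ of $\fS/p^n$-modules, with a $\varphi$-linear endomorphism whose linearization is an isomorphism after inverting $E$. It admits the following natural isomorphisms.
\begin{enumerate}
\item If $\fX$ is a smooth formal $\calO_K$-scheme lifting $X$, then $\varphi$-equivariantly
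\[
R\Gamma_{\fS,n}(X)\simeq R\Gamma_\fS(\fX)/p^n .
\]
\item (de Rham comparison) $R\Gamma_{\fS,n}(X)\otimes_{\fS,\theta}\calO_K\simeq R\Gamma_{\mathrm{dR}}(X/\calO_m)\otimes_{\calO_m}\calO_K/p^n$.
\item (Crystalline comparison) $R\Gamma_{\fS,n}(X)\otimes_\fS W(k)\simeq R\Gamma_{\mathrm{crys}}(X_k/W_n(k))$, $\varphi$-equivariantly.
\item (\'Etale comparison) There is a functorial perfect complex $R\Gamma_{\et,n}(X)$ of $\Z/p^n$-modules with an action of $G_K$ such that, $\varphi$-equivariantly,
\[
R\Gamma_{\fS,n}(X)\otimes_\fS A_{\inf}[\tfrac1\mu]\simeq R\Gamma_{\et,n}(X)\otimes_{\Z_p}A_{\inf}[\tfrac1\mu].
\]
For $\fX$ as in (1), one has $R\Gamma_{\et,n}(X)\simeq R\Gamma_\et(\fX_C,\Z/p^n)$, $G_K$-equivariantly.
\end{enumerate}
\end{theorem}

For individual cohomology groups, the degree can take the place of the dimension, and properness is not needed.

\begin{theorem}\label{thm:degree}
Assume $m>e\,b(n,d)$, and let $i\le d$. On smooth formal $\calO_K$-schemes of arbitrary dimension, the functors
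\[
\fX\mapsto H^i(R\Gamma_\fS(\fX)/p^n),\qquad \fX\mapsto H^i_\et(\fX_C,\Z/p^n),
\]
with values in $\fS$-modules with Frobenius and in $G_K$-modules, factor through $\fX\mapsto\fX\otimes_{\calO_K}\calO_m$.
\end{theorem}

\subsection{Optimality}

The inequality cannot be weakened for any value of $p$, $e$, $n$ or $d$. This remains so if one considers only projective schemes and asks only about isomorphism classes.

\begin{theorem}\label{thm:sharp}
Assume $m\le e\,b(n,d)$. There are a complete discretely valued extension $K'/K$, with perfect residue field and uniformizer $\varpi$, and smooth projective $\calO_{K'}$-schemes $\fX$, $\fX'$ of relative dimension $d$, such that:
\begin{enumerate}
\item $\fX$ and $\fX'$ are isomorphic modulo $\varpi^m$;
\item the groups $H^d_\et(-,\Z/p^n)$ of their geometric generic fibres are not isomorphic as representations of $G_{K'K_\infty}$;
\item the Breuil--Kisin modules $H^d(R\Gamma_\fS(\fX)/p^n)$ and $H^d(R\Gamma_\fS(\fX')/p^n)$, formed over $K'$, are not isomorphic.
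\end{enumerate}
If $k$ is finite, then $K'$ can be taken finite and unramified over $K$.
\end{theorem}

The proof shows that the lattices $H^d_\et(-,\Z_p)/\text{torsion}$ already differ modulo $p^n$, so the failure is not caused by torsion in cohomology.

\begin{remark}[Comparison with earlier work]
The closest result is due to Hahn, Levy and Senger \cite[\S 1.2]{HLS}. Put $l=\lceil\log_p\frac{d+1}{p-1}\rceil$. For $K=\Q_p$ they construct a mod $p^n$ cohomology theory, with values in $F$-gauges, on smooth $\Z/p^m$-schemes of dimension at most $d$, where
\[
m=n\cdot\max(n+1,\,l+2).
\]
They also recover \'etale cohomology over ramified bases from the reduction modulo a power of $p$. The observation that such a theory exists for unliftable schemes is theirs. So is the outline of our construction: first factor a truncation of prismatic cohomology through the reduction, and then show, as in \cite{TVX}, that the truncation loses nothing in bounded weights.

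For $K=\Q_p$ our condition reads
\[
m\ge n+l+1 .
\]
This agrees with \cite{HLS} for $n=1$, is smaller for every $n\ge2$, and is linear rather than quadratic in $n$. The optimality statement in \cite[\S 1.1]{HLS} concerns truncated syntomic cohomology of the rings $\Z/p^j$, and gives no examples among smooth schemes.

For $d=1$, the number $b(n,1)=n+\frac1{p-1}$ can be seen in the Serre--Tate theory of ordinary elliptic curves. For $d<p$, the number $b(n,d)=n+\frac d{p-1}$ is familiar from Fontaine's work on ramification \cite{Fontaine}, and logarithmic terms occur in the ramification bounds of Caruso and Liu \cite{CL}. Local constancy of Galois representations in $p$-adic families, with no explicit radius, is due to Kisin \cite{Kisin}. We do not treat multiplicative structures or semistable reduction.
\end{remark}

\subsection{Overview of the paper}

After some reminders in \S\ref{sec:reminders}, we show in \S\ref{sec:gauges} how to recover a Nygaard-filtered complex of height at most $d$ from its reduction modulo an ideal $J$ on which the $d$-th divided Frobenius is contracting. The truncation in \cite{HLS} is by a power of $v_1$ whose exponent is divisible by $p^{n-1}$. We use instead an ideal slightly smaller than $(\mu^d)$. It exists only over covers of $\calO_K$ containing $\calO_C$, so we need a map out of the prismatic cohomology of the truncated base that is independent of all choices. This map is built in \S\ref{sec:retraction}, where the number $b(n,d)$ appears. Theorems~\ref{thm:main} and~\ref{thm:degree} follow by descent in \S\ref{sec:construction}.

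In \S\ref{sec:family} we write down a two-parameter family of smooth projective $d$-folds whose monodromy near a boundary divisor detects the $d$-th polylogarithm modulo $p^n$. In \S\ref{sec:sharp} we show that this polylogarithm is not constant on a disc of radius $|p|^{b(n,d)}$. A maximum principle carries this from the boundary to the locus of good reduction, which proves Theorem~\ref{thm:sharp}. These two sections are independent of the others.

\subsection*{Conventions}
Derived categories are $\infty$-categories, and tensor products, limits and quotients of complexes are derived. We write $D^{>d}$ for the complexes with no cohomology in degrees $\le d$. Smooth (formal) schemes are quasicompact and quasiseparated, and $\fX_C$ is the adic generic fibre. For $\fX$ not proper, $R\Gamma_\fS(\fX)$ is defined by \cite[Theorem 11.2]{BMS2}. The valuation $v$ on $C$ satisfies $v(p)=1$, and $v(x)=v(x^\sharp)$ for $x\in C^\flat$.

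\section{Reminders on prismatic cohomology}\label{sec:reminders}

Put $\xi=\mu/\varphi^{-1}(\mu)$ and $\tilde\xi=\varphi(\xi)=\varphi(\mu)/\mu$. These generate the kernels of Fontaine's map $\theta:A_{\inf}\to\calO_C$ and of $\tilde\theta=\theta\varphi^{-1}$. For a $p$-complete $\calO_C$-algebra $R$, let $\Prism_R$ be its derived prismatic cohomology relative to $(A_{\inf},(\tilde\xi))$. It has a Nygaard filtration, a filtration $I^\star\Prism_R=(\tilde\xi)^\star\otimes\Prism_R$, and a filtered Frobenius
\[
\varphi:\calN^{\ge\star}\Prism_R\to I^\star\Prism_R .
\]
These data agree with their absolute versions, so they depend only on the ring $R$ \cite[\S\S 4.4, 5.5--5.7]{BL}. We extend them to formal schemes by Zariski descent. We use the following facts.

\begin{enumerate}
\item[(P1)] The complex $\overline\Prism_R=\Prism_R/I$ has an exhaustive multiplicative filtration $\Fil_i$ with graded pieces $\wedge^iL_{R/\calO_C}[-i]$, all $p$-completed. The map $\tilde\xi^{-i}\varphi$ identifies the graded piece $\calN^i\Prism_R$ with $\Fil_i\overline\Prism_R$. See \cite[\S 7.2, Theorem 12.2]{BS} and \cite[\S 5.1]{BL}.

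\item[(P2)] If $S$ is quasiregular semiperfectoid, then $(\Prism_S,I)$ is the initial prism with a map $S\to\Prism_S/I$. One has $\calN^{\ge i}\Prism_S=\varphi^{-1}(I^i)$, and $\varphi$ identifies $\Prism_S/\calN^{\ge1}$ with $S\subset\overline\Prism_S$. See \cite[Propositions 7.2, 7.10, Theorem 12.2]{BS}.

\item[(P3)] If $\mathfrak Y$ is smooth over $\calO_C$, then $\varphi:\calN^{\ge j}\Prism_{\mathfrak Y}\to I^j\Prism_{\mathfrak Y}$ is an equivalence once $j$ is at least the relative dimension. This follows from the description of the Nygaard filtration by $L\eta$; see \cite[Proposition 9.10]{BMS2} and \cite[Theorem 15.3]{BS}.

\item[(P4)] For $Y$ smooth over a quasiregular semiperfectoid $S$, there is a natural de Rham specialization $\Prism_Y\otimes_{\Prism_S}S\to R\Gamma_{\mathrm{dR}}(Y/S)$. It is an equivalence for $S=\calO_C$. If $S$ is a perfect $\mathbb F_p$-algebra, then $\Prism_S=W(S)$ and $\Prism_Y\simeq R\Gamma_{\mathrm{crys}}(Y/W(S))$. See \cite[\S\S 4.6, 5.2, 5.4]{BL}.

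\item[(P5)] Let $\fX$ be smooth over $\calO_K$. For a bounded prism $P$ in the absolute prismatic site $(\calO_K)_\Prism$, write $\overline P=P/I$, and let $R\Gamma_\Prism(\fX/P)$ be the prismatic cohomology of $\fX_{\overline P}$ relative to $P$. It commutes with completed base change in $P$. Moreover
\[
R\Gamma_\Prism(\fX/\fS)\simeq R\Gamma_\fS(\fX),\qquad \big((R\Gamma_\Prism(\fX/A_{\inf})/p^n)[1/\tilde\xi]\big)^{\varphi=1}\simeq R\Gamma_\et(\fX_C,\Z/p^n).
\]
See \cite[Theorems 1.8, 9.1, \S 15.2]{BS}.
\end{enumerate}

\begin{lemma}[K\"unneth formula]\label{lem:kunneth}
The functor $R\mapsto\calN^{\ge\star}\Prism_R$ takes $p$-completed derived tensor products of $\calO_C$-algebras to $(p,\tilde\xi)$-completed tensor products of filtered algebras.
\end{lemma}

\begin{proof}
It is enough to check this on $\calN^{\ge0}$ modulo $\tilde\xi$, and on the associated graded. By (P1) these are $\overline\Prism_R$ and the Rees algebra of its filtration. In both cases we are reduced to the K\"unneth formula for $\bigoplus_i\wedge^iL_{R/\calO_C}[-i]$.
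\end{proof}

\begin{notation}\label{not:S}
Let $S^\bullet$ be the $p$-completed \v Cech nerve of the quasisyntomic cover $\calO_K\to\calO_C$. Until the end of \S\ref{sec:construction}, the letter $S$ denotes one of the rings $S^j$, and $S_m=S/\varpi^m$. Both $S$ and $S_m$ are quasiregular semiperfectoid, and $S$ is $p$-torsion-free. Each $\calO_K$-algebra map $\iota:\calO_C\to S$ induces a map $\iota:A_{\inf}\to\Prism_S$. The element $\iota(\tilde\xi)$ generates $I$; we write $\tilde\xi$ for any one of these generators.

By (P1), the modules $\overline\Prism_S$, $\Fil_i\overline\Prism_S$ and $\overline\Prism_S/\Fil_i$ are $p$-completely flat over $S$, hence $p$-torsion-free. So $(p,\tilde\xi)$ is a regular sequence in $\Prism_S$ in either order, and $\Prism_S/\calN^{\ge i}$ is $p$-torsion-free.

The prism $A_{\inf}$ covers the final object of $(\calO_K)_\Prism$, and its \v Cech nerve is $\Prism_{S^\bullet}$. For $P\in(\calO_K)_\Prism$, the coproduct $P^j$ of $P$ and $\Prism_{S^j}$ exists, and $P\to P^0$ is completely faithfully flat with \v Cech nerve $P^\bullet$ \cite[Proposition 7.11, \S 15.1]{BS}.
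\end{notation}

\section{Truncated Nygaard filtrations}\label{sec:gauges}

We define an operation that does not see reduction modulo a contracting ideal, and that does not change objects of height at most $d$. Contraction arguments of this kind are standard; compare \cite[Lemma 7.22]{BMS2}, \cite{Lau}, \cite{TVX} and \cite{HLS}. The version below needs no finiteness conditions.

\subsection{Gauges}

Let $DF_d$ be the $\infty$-category of diagrams $M^d\to\dots\to M^0$ in $D(\Z)$, with Day convolution for the operation $(i,j)\mapsto\min(i+j,d)$. Forgetting the steps beyond $d$ is a symmetric monoidal functor from $\mathbb N$-filtered complexes to $DF_d$, because it is left Kan extension along $\min(-,d)$. We apply it without comment. For a complex $L$, let $\ul L$ be the constant diagram. Since $\ul\Z$ is free on a generator in filtration degree $d$, we have
\begin{equation}\label{eq:const}
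M\otimes\ul\Z\simeq\ul{M^0}.
\end{equation}

Put $A=A_S=\Prism_S/p^n$. The ideals $\calA^i=\calN^{\ge i}\Prism_S/p^n\subset A$ form a commutative algebra $\calA=\calA_S$ in $DF_d$, with a Frobenius $\varphi:\calA\to I^\star A$. For an $\calA$-module $M$ and for $L\in D(A)$, define objects of $D(A)$ by
\[
\sigma(M)=I^{-d}\otimes_A(M\otimes_{\calA,\varphi}I^\star A)^d,\qquad \Phi(L)=I^{-d}\otimes_A\varphi^*L .
\]
From the definitions and \eqref{eq:const} we get
\begin{equation}\label{eq:sigma}
\sigma(\calA\otimes_AL)\simeq\varphi^*L,\qquad \sigma(\ul L)\simeq\Phi(L),\qquad M\otimes_\calA\ul L\simeq\ul{M^0\otimes_AL}.
\end{equation}

\begin{definition}
A \emph{$d$-gauge} is an $\calA$-module $M$ with a map $\phi_M:\sigma(M)\to M^0$. We write $Q(M)$ for the cofibre of $\phi_M$. A \emph{Frobenius module} is an $\calA$-module $M$ with a filtered map $M\to I^\star\otimes_AM^0$ that is linear over $\varphi:\calA\to I^\star A$.
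\end{definition}

Frobenius modules have an evident tensor product. Each Frobenius module gives a $d$-gauge, by linearizing and passing to filtration degree $d$. For every $d$-gauge, $M^0$ has a natural Frobenius
\[
\varphi^*M^0\simeq\sigma(\calA\otimes_AM^0)\to\sigma(M)\to M^0 .
\]
For a Frobenius module this is the given map in filtration degree $0$.

\begin{construction}\label{cons:E}
For a $d$-gauge $M$, put
\[
\Theta(M)=M\times_{\ul{M^0}}\ul{\sigma(M)},
\]
and let $\mathrm{pr}:\Theta(M)\to M$ be the projection. Then $\Theta(M)^0=\sigma(M)$ and $\mathrm{pr}^0=\phi_M$. So $\phi_{\Theta(M)}=\sigma(\mathrm{pr})$ makes $\Theta(M)$ a $d$-gauge and $\mathrm{pr}$ a map of $d$-gauges. Given a map of bounded prisms $\Prism_S\to P$, define
\[
\calE(M,P)=\lim_r\big(\Theta^r(M)^0\,\widehat\otimes_{\Prism_S}P\big).
\]
This is an $I$-complete $P/p^n$-complex with a Frobenius and a $\varphi$-equivariant map to $M^0\widehat\otimes_{\Prism_S}P$. It is exact in $M$. It is also natural in $(S,M,P)$, since each step can be carried out in diagram categories.
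\end{construction}

\begin{lemma}\label{lem:cofibre}
The cofibre of $\Theta^{r+1}(M)^0\to\Theta^r(M)^0$ is $\Phi^r(Q(M))$.
\end{lemma}

\begin{proof}
This cofibre is $Q(\Theta^rM)$. The cofibre of $\mathrm{pr}$ is $\ul{Q(M)}$, so $Q(\Theta M)\simeq\Phi(Q(M))$ by \eqref{eq:sigma}. Now use induction.
\end{proof}

\subsection{Contracting ideals}

\begin{definition}
Let $J\subset\calA^d$ be an ideal of $A$ with $\varphi(J)\subset I^dJ$. Put $J_0=J$, and let $J_{r+1}$ be the ideal generated by $\tilde\xi^{-d}\varphi(J_r)$. We call $J$ \emph{contracting} if $J_a\subset I^nJ$ for some $a$.
\end{definition}

For such an ideal, $\ul J\subset\calA$ is a Frobenius submodule. Hence $\calB=\calA/\ul J$ is a commutative algebra in Frobenius modules, with $\calB^i=\calA^i/J$.

\begin{proposition}\label{prop:contract}
If $J$ is contracting and $M$ is a Frobenius module, then $\calE(M,P)\to\calE(M\otimes_\calA\calB,P)$ is an equivalence.
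\end{proposition}

\begin{proof}
By \eqref{eq:sigma}, the fibre of $M\to M\otimes_\calA\calB$ is $\ul L$ with $L=J\otimes_AM^0$. Its structure map is the tensor product of $\Phi(J)\to J$ and $\varphi^*M^0\to M^0$. We have $\Theta^r(\ul L)=\ul{\Phi^rL}$, and the tower $\{\Phi^rL\}$ is the tensor product of the towers $\{\Phi^rJ\}$ and $\{\varphi^{r*}M^0\}$. As $\calE(\ul L,P)$ is $I$-complete, it suffices to show that $\{\Phi^rJ\otimes_AA/I\}$ is pro-zero.

The complex $\Phi^aJ$ lies in $D^{\le0}$, and the image of its $H^0$ in $J$ is $J_a\subset\tilde\xi^nJ$. Since $\tilde\xi$ is a non-zero-divisor, the map $\Phi^aJ\to J$ is divisible by $\tilde\xi^n$. Therefore $\Phi^{a+r}J\to\Phi^rJ$ is divisible by $\varphi^r(\tilde\xi)^n$. This element lies in $(p,\tilde\xi)^nA\subset IA$, so the map vanishes after base change to $A/I$.
\end{proof}

\section{The prismatic cohomology of the truncated base}\label{sec:retraction}

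In this section and the next we assume $m>e\,b(n,d)$. We define a contracting ideal $J\subset A_S$ and extend the projection $\Prism_S\to A_S/J$ to $\Prism_{S_m}$, naturally in $S$.

\subsection{The ideal}

\begin{lemma}\label{lem:c}
There are a unit $w\in\calO_C^\flat$ with $w^\sharp\in1+\varpi\calO_K$ and a nonzero non-unit $\tau\in\calO_C^\flat$ such that the element
\[
c=[w]^{p^{n+s}}-1\in A_{\inf}
\]
lies in $(p^n,\mu^d[\tau])$, and $\theta(c)$ generates $\varpi^m\calO_K$.
\end{lemma}

\begin{proof}
Put $\nu=d/(p^s(p-1))$, so that $\frac1{p-1}\le\nu<\frac p{p-1}$. The element $a=\varpi^m/p^{n+s}$ has $v(a)>\nu$. Choose $w$ with $w^\sharp=1+a$. Since $v(a)>\frac1{p-1}$, the element $\theta(c)=(1+a)^{p^{n+s}}-1$ has valuation $n+s+v(a)=v(\varpi^m)$.

Write $(w^{1/p})^\sharp=1+x$. If $v(x)\le\nu/p$, then $v(x)<\frac1{p-1}$ and so $v(a)=p\,v(x)\le\nu$, which is false. Thus $v(x)>\nu/p$. As $\nu/p<1$ and $\sharp$ is additive modulo $p$, it follows that $v(w^{1/p}-1)>\nu/p$. Hence
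\[
v(w^{p^{s+1}}-1)>p^{s+1}\nu=\frac{dp}{p-1}=d\cdot v(\epsilon-1).
\]
So $[w]^{p^{s+1}}\equiv1$ modulo $(p,\mu^d[\tau])$ for a suitable $\tau$. Now raise this congruence to the power $p^{n-1}$.
\end{proof}

Fix $w$, $\tau$ and $c$. The projection $\Prism_S\to\Prism_S/\calN^{\ge1}=S$ lifts uniquely to a map of $\delta$-rings $\Prism_S\to W(S)$. Its kernel $\fa$ is a $\delta$-ideal contained in $\calN^{\ge1}\Prism_S$. An element $\eta$ with $\delta(\eta)=0$ maps to a Teichm\"uller vector, so
\begin{equation}\label{eq:rankone}
\delta(\eta)=0\ \text{ and }\ \eta-1\in\calN^{\ge1}\Prism_S\quad\Longrightarrow\quad\eta-1\in\fa .
\end{equation}
In particular $\iota(\mu)\in\fa$ for every $\iota$, and $\tilde\xi$ maps to $p$, which is a non-zero-divisor in $W(S)$. Therefore
\begin{equation}\label{eq:phia}
\varphi(\fa)\subset I\cap\fa=I\fa .
\end{equation}

\begin{definition}
Let $J=J_S\subset A_S$ be the ideal generated by $\fa^{d+1}$ and by the elements $\iota(\mu^d[\tau])$, for all $\calO_K$-algebra maps $\iota:\calO_C\to S$. Put $\calB=\calB_S=\calA_S/\ul J$ and $B=\calB^0=A_S/J$.
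\end{definition}

\begin{lemma}\label{lem:J}
The ideal $J$ is contracting and functorial in $S$. It contains all the elements $\iota(c)$, and a power of $I$.
\end{lemma}

\begin{proof}
Functoriality is clear, and $J\subset\fa^dA\subset\calA^d$. By \eqref{eq:phia} and the identity $\varphi(\mu^d[\tau])=\tilde\xi^d\mu^d[\tau]^p$, we have $\varphi(J)\subset I^dJ$ and
\[
J_r\subset I\varphi(I)\cdots\varphi^{r-1}(I)\,\fa^{d+1}A+\sum_\iota\iota(\mu^d[\tau]^{p^r})A .
\]
Each $\varphi^j(I)$ lies in $(p,I)$, and $[\tau]$ is $(p,\tilde\xi)$-adically nilpotent in $A_{\inf}$. So $J_r\subset I^nJ$ for large $r$. The last assertions follow from Lemma~\ref{lem:c} and from the fact that $\mu^d[\tau]$ is nonzero modulo $p$.
\end{proof}

\subsection{The extension}

Let $\overline S$ be the direct limit perfection of $S/p$. The map $\Prism_S\to\Prism_{\overline S}=W(\overline S)$ factors through $W(S)$. It therefore kills $\fa$ and induces a map $B\to W_n(\overline S)$. Note also that $\calB^0/\calB^1=S/p^n$.

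\begin{proposition}\label{prop:rho}
There is a map $\rho:\calN^{\ge\star}\Prism_{S_m}\to\calB_S$ of $\calN^{\ge\star}\Prism_S$-algebras in $DF_d$ that commutes with the filtered Frobenius maps and is natural in $S$. Its composites with $B\to S/p^n$ and $B\to W_n(\overline S)$ are the canonical maps.
\end{proposition}

\begin{proof}
All rings involved are discrete, so the compatibilities are equalities of maps.

\smallskip
\emph{Construction.} Fix $\iota$, and write $c$ for $\iota(c)$. The element $\varphi(c)$ has the form $\eta-1$ with $\delta(\eta)=0$, so it generates a $\delta$-ideal. Its image in $\overline\Prism_S$ is a unit multiple of $\varpi^m$, hence a non-zero-divisor. It follows that $D=\Prism_S/\varphi(c)$ is $\tilde\xi$-torsion-free. Thus $(D,ID)$ is a prism with a map $S_m\to D/I$. By (P2) we obtain a map of $\delta$-$\Prism_S$-algebras
\[
\rho_\iota:\Prism_{S_m}\to D .
\]
Since $c$ divides $\varphi(c)$ and vanishes in $B$, we may compose $\rho_\iota$ with $D\to B$. Let $\rho$ be the composite.

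\smallskip
\emph{Filtrations and Frobenius.} Let $i\le d$. The map $\varphi:\Prism_S/\calN^{\ge i}\to\Prism_S/I^i$ is injective, and its image is an $A_{\inf}$-submodule because $\varphi$ is bijective on $A_{\inf}$. By (P1), its cokernel is a successive extension of the modules $\overline\Prism_S/\Fil_j$ with $j<i$. So the cokernel has no $\varphi(c)$-torsion.

Take $x\in\calN^{\ge i}\Prism_{S_m}$ and lift $\rho_\iota(x)$ to $y\in\Prism_S$. Then $\varphi(y)\equiv\varphi(c)y'$ modulo $I^i$ for some $y'$. By the previous paragraph, $y'\equiv\varphi(y'')$ modulo $I^i$ for some $y''$. Hence $y_1=y-cy''$ lies in $\calN^{\ge i}\Prism_S$. It maps to $\rho(x)$ in $B$, so $\rho(x)\in\calB^i$. In $D$ we have $\varphi(y_1)=\rho_\iota(\varphi(x))$, and we may divide this equation by $\tilde\xi^i$. This shows that $\rho$ commutes with $\tilde\xi^{-i}\varphi$.

\smallskip
\emph{A generator.} Put $Y=\varphi(c)/\tilde\xi\in\Prism_{S_m}$. We claim that the $\delta$-$\Prism_S$-subalgebra generated by $Y$ surjects onto every quotient $\Prism_{S_m}/(p,I)^a$. Let $D'\subset\Prism_{S_m}$ be the image of the derived $(p,I)$-completion of the free $\delta$-$\Prism_S$-algebra on $Y$. It is a derived complete, $\tilde\xi$-torsion-free $\delta$-ring in which $\tilde\xi$ divides $\varphi(c)$. So it is a prism with a map $S_m\to D'/\tilde\xi$. By (P2) the inclusion $D'\subset\Prism_{S_m}$ has a section, and is therefore an equality. This proves the claim.

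\smallskip
\emph{Independence of $\iota$.} Define ideals of $\Prism_S$ by
\[
\fb_0=\fa,\qquad\fb_{j+1}=p\fb_j+\fb_j^p .
\]
They are $\delta$-ideals, because products of $\delta$-ideals are $\delta$-ideals and $\delta(px)=(1-p^{p-1})x^p+p\delta(x)$. We have $\fb_{s+1}\subset(p)+\fa^{p^{s+1}}$ and $p^{s+1}\ge d+1$. Hence $\fb_{s+1}B\subset pB$, and by induction $\fb_{s+j}B\subset p^jB$. In particular $\fb_{n+s}B=0$.

Let $\iota'$ be a second map, and put $c'=\iota'(c)$ and $Y'=\varphi(c')/\tilde\xi$. The unit $\eta=\iota'([w])/\iota([w])$ has $\delta(\eta)=0$. It maps to $1$ in $S$ because $w^\sharp\in\calO_K$. By \eqref{eq:rankone} and \eqref{eq:phia}, we get $\eta^p=\varphi(\eta)\in1+I\fb_0$. The binomial theorem shows that $p$-th powers carry $1+I\fb_j$ into $1+I\fb_{j+1}$. Therefore
\[
Y'-Y=\iota([w])^{p^{n+s+1}}\cdot\frac{\eta^{p^{n+s+1}}-1}{\tilde\xi}
\]
is the image of an element of $\fb_{n+s}$. Now $\rho_\iota(Y)=0$ and $\rho_{\iota'}(Y')=0$. So the two maps of $\delta$-$\Prism_S$-algebras
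\[
\Prism_{S_m}\rightrightarrows\Prism_S/(\varphi(c),\varphi(c'),\fb_{n+s})
\]
agree on $Y$. The target maps to $B$, which is killed by a power of $(p,I)$. By the previous step, the two maps to $B$ are equal.

\smallskip
\emph{Conclusion.} Naturality for a map $f:S\to S'$ follows by computing $\rho$ with $\iota$ and $f\circ\iota$. The composite to $S/p^n$ kills $\calN^{\ge1}$ and is $\Prism_S$-linear, so it is the canonical map through $S_m$. Finally, $\Prism_S\to W(\overline S)$ kills $c$, since $w^\sharp$ maps to $1$ in $\overline S$. So it factors through a map of prisms $D\to W(\overline S)$, whose composite with $\rho_\iota$ is the canonical map by (P2).
\end{proof}

\section{Breuil--Kisin cohomology}\label{sec:construction}

We now define the cohomology theory on every prism over $\calO_K$, compare it with the cohomology of a lift, and deduce Theorems~\ref{thm:main} and~\ref{thm:degree}.

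\begin{construction}
Let $X$ be smooth over $\calO_m$, and put $X_S=X\otimes_{\calO_m}S_m$. By Proposition~\ref{prop:rho},
\[
M_S(X)=\calN^{\ge\star}\Prism_{X_S}\otimes_{\calN^{\ge\star}\Prism_{S_m},\,\rho}\calB_S
\]
is a Frobenius module over $\calA_S$, naturally in $X$ and $S$. For $P\in(\calO_K)_\Prism$ and $P^\bullet$ as in Notation~\ref{not:S}, put
\[
R\Gamma_n(X/P)=\Tot\calE(M_{S^\bullet}(X),P^\bullet).
\]
This is a complete $P/p^n$-complex with Frobenius, functorial in $X$ and $P$. Define
\[
R\Gamma_{\fS,n}(X)=R\Gamma_n(X/\fS),\qquad R\Gamma_{\et,n}(X)=\big(R\Gamma_n(X/A_{\inf})[1/\tilde\xi]\big)^{\varphi=1}.
\]
The group $G_K$ acts on the second complex through its action on the prism $A_{\inf}$.
\end{construction}

\begin{proposition}\label{prop:lift}
Let $\fX$ be smooth over $\calO_K$, with reduction $X$. There are natural $\varphi$-equivariant maps
\[
\calE(M_S(X),P)\to R\Gamma_\Prism(\fX/P)/p^n,\qquad R\Gamma_n(X/P)\to R\Gamma_\Prism(\fX/P)/p^n,
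\]
the first for $P$ under $\Prism_S$ and the second for all $P\in(\calO_K)_\Prism$. If $\dim X\le d$, they are equivalences. If $\overline P$ is $p$-torsion-free, their cofibres lie in $D^{>d}$.
\end{proposition}

\begin{proof}
The second map is obtained from the first by totalization and flat descent, so we treat only the first. Consider the Frobenius module $\widetilde M_S=\calN^{\ge\star}\Prism_{\fX_S}/p^n$. Since $p$ and $I$ are nilpotent in $B$, Lemma~\ref{lem:kunneth} gives $\widetilde M_S\otimes_\calA\calB\simeq M_S(X)$. Using Proposition~\ref{prop:contract}, we define the map as
\[
\calE(M_S(X),P)\xleftarrow{\ \simeq\ }\calE(\widetilde M_S,P)\to\widetilde M_S^0\,\widehat\otimes_{\Prism_S}P\simeq R\Gamma_\Prism(\fX/P)/p^n .
\]
The last equivalence is the natural map from absolute to relative cohomology; it is an equivalence by Lemma~\ref{lem:kunneth} and (P5). By Lemma~\ref{lem:cofibre}, the cofibre of the composite is a limit of finite extensions of the complexes $\Phi^r(Q(\widetilde M_S))\widehat\otimes_{\Prism_S}P$. By Lemma~\ref{lem:kunneth}, the formation of $Q(\widetilde M_S)$ commutes with base change along $\iota$ after completion. So we may take $S=\calO_C$ when computing these complexes.

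In that case $\varphi:\calA\to I^\star A$ is an isomorphism. Hence $Q(\widetilde M_S)$ is isomorphic to the cofibre of
\[
\varphi^*\calN^{\ge d}\Prism_{\fX_S}/p^n\to I^d\Prism_{\fX_S}/p^n .
\]
By (P3), it vanishes if $\dim X\le d$. In general, (P3) and (P1) show that it is a finite extension of complexes $(\overline\Prism_{\fX_S}/\Fil_j)/p^n$ with $j\ge d$. It follows that $\Phi^r(Q(\widetilde M_S))\widehat\otimes P$ is a finite extension of complexes
\[
R\Gamma(\fX,\Omega^i_{\fX/\calO_K}/p^n)[-i]\otimes_{\calO_K/p^n}P/(p^n,\varphi^r(\tilde\xi)),\qquad i>d .
\]
If $\overline P$ is $p$-torsion-free, then $(p^n,\varphi^r(\tilde\xi))$ is a regular sequence in $P$. The displayed complex is then the cohomology of a quasicoherent sheaf, shifted by $-i$, and so it lies in $D^{>d}$. This condition is stable under extensions and limits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
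Apply Proposition~\ref{prop:lift} with $P=\fS$ and $P=A_{\inf}$, and use (P5). Inverting $\tilde\xi$ and taking Frobenius fixed points both preserve $D^{>d}$. A map with cofibre in $D^{>d}$ is an isomorphism on $H^i$ for $i\le d$. So the two functors are $H^i(R\Gamma_{\fS,n}(X))$ and $H^i(R\Gamma_{\et,n}(X))$.
\end{proof}

\begin{proposition}\label{prop:crystal}
Let $X$ be smooth over $\calO_m$ of dimension at most $d$. Then $P\mapsto R\Gamma_n(X/P)$ commutes with completed base change, and naturally in $S$,
\begin{equation}\label{eq:modJ}
R\Gamma_n(X/\Prism_S)\otimes_AB\simeq\Prism_{X_S}\otimes_{\Prism_{S_m},\,\rho}B .
\end{equation}
\end{proposition}

\begin{proof}
Put $\calE_S=\calE(M_S(X),\Prism_S)$. For a map $S\to S'$ in $S^\bullet$ and a prism $P$ under $\Prism_{S'}$, there are natural maps
\[
\calE_S\,\widehat\otimes_{\Prism_S}P\to\calE(M_{S'}(X),P),\qquad\calE_S\otimes_AB\to M_S(X)^0 .
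\]
We claim that they are equivalences. All terms satisfy descent for finite Zariski covers of $X$, so we may assume that $X$ is affine. Then $X$ lifts to $\calO_K$, and the claim follows from Proposition~\ref{prop:lift} and its proof, which identify $\calE_S$ with $\widetilde M_S^0$.

Thus $\calE_{S^\bullet}$ is a descent datum on $\Prism_{S^\bullet}$. By flat descent it defines a crystal of complete complexes on $(\calO_K)_\Prism$. Its value on $P$ is $\Tot(\calE_{S^\bullet}\widehat\otimes P^\bullet)\simeq R\Gamma_n(X/P)$, and its value on $\Prism_S$ is $\calE_S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Proposition~\ref{prop:lift} for $P=\fS$. That the linearized Frobenius becomes an isomorphism after inverting $E$ can be checked on affine opens. These lift, so it follows from Proposition~\ref{prop:lift} and \cite[Theorem 11.2]{BMS2}.

\smallskip
\emph{De Rham comparison.} For $R=\calO_K$ or $R=S$, the pair $(W(R),(p))$ is an object of $(\calO_K)_\Prism$ through the map $R=W(R)/VW(R)\to W(R)/p$ induced by the Witt vector Frobenius. The $\delta$-maps $\fS\to W(\calO_K)$ and $\Prism_S\to W(S)$, which lift $\theta$ and $\Prism_S\to S$, are maps in this site. Comparing both base changes over $W(S)$, and then using \eqref{eq:modJ} and Proposition~\ref{prop:rho}, we get
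\[
R\Gamma_{\fS,n}(X)\otimes_{\fS,\theta}S\simeq R\Gamma_n(X/\Prism_S)\otimes_{\Prism_S}S\simeq\Prism_{X_S}\otimes_{\Prism_{S_m}}S/p^n .
\]
By (P4), the right side maps to $R\Gamma_{\mathrm{dR}}(X/\calO_m)\otimes_{\calO_m}S/p^n$. To see that this map is an equivalence, we may assume that $X$ lifts. Lemma~\ref{lem:kunneth} then reduces the assertion to (P4) over $\calO_C$. Everything is natural in $S$, so descent along $\calO_K/p^n\to S^\bullet/p^n$ gives (2).

\smallskip
\emph{Crystalline comparison.} The map $\fS\to W(k)$ is the composite $\fS\to W(\calO_K)\to W(k)$. The same argument gives $\varphi$-equivariant equivalences
\[
R\Gamma_{\fS,n}(X)\otimes_\fS W(\overline S)\simeq\Prism_{X_S}\otimes_{\Prism_{S_m}}W_n(\overline S)\simeq R\Gamma_{\mathrm{crys}}(X_{\overline S}/W_n(\overline S)).
\]
The rings $\overline S{}^\bullet$ form the \v Cech nerve of $k\to\overline k$, so (3) follows by descent.

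\smallskip
\emph{Perfectness and \'etale comparison.} The complex $R\Gamma_{\fS,n}(X)$ is $z$-complete. By (3) and properness, its reduction modulo $z$ is perfect over $W_n(k)$. Hence it is perfect over $\fS/p^n$. Proposition~\ref{prop:crystal} identifies its base change to $A_{\inf}$ with $R\Gamma_n(X/A_{\inf})$. Inverting either $\mu$ or $\tilde\xi$ in $A_{\inf}/p^n$ gives $W_n(C^\flat)$. A perfect complex over $W_n(C^\flat)$ with invertible Frobenius is the base change of its fixed points, and these form a perfect $\Z/p^n$-complex \cite[\S 3]{BS2}. This proves the first part of (4). The second follows from Proposition~\ref{prop:lift} and (P5).
\end{proof}

\section{A family with polylogarithmic monodromy}\label{sec:family}

We turn to the examples. In this section we construct the family and compute part of its monodromy over $\mathbb C$.

\begin{notation}
Fix embeddings of $\overline\Q$ into $\mathbb C$ and into $C$. Let $\ell\ne p$ be an odd prime, $\omega=\exp(2\pi\sqrt{-1}/\ell)$, and $\Lambda=\Z[1/\ell,\omega]$. Let $s'\ge-1$ be the integer with $p^{s'}<d\le p^{s'+1}$. From now on,
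\[
N=n+s',\qquad\nu=\frac d{p^{s'}(p-1)} .
\]
Then $\nu>\frac1{p-1}$ and $N+\nu=b(n,d)$. (If $d=p^s$ then $s'=s-1$, and otherwise $s'=s$.)
\end{notation}

\subsection{The family}

Let $t,q$ be variables, put $\lambda=1+q$, and let
\[
h(t,q)=t\,\lambda\,\frac{\lambda^\ell-1}q\,(t^\ell-1)(t^\ell-\lambda^\ell)(\lambda^\ell t^\ell-1)\prod_{\beta\in\{1,\lambda,t,\lambda t\}}(1-q^\ell\beta^\ell)\in\Z[t,q].
\]
Note that $h(t,0)=\ell t(t^\ell-1)^3$. Over $V=\Spec\Lambda[t,q,1/(qh)]$, consider the cyclic covers of $\mathbb P^1$ given by
\[
\Gamma_0:\ y^\ell=\frac{(x^\ell-1)(x-t)}{(x^\ell-\lambda^\ell)(x-\lambda t)},\qquad\Gamma_1=\dots=\Gamma_d:\ y^\ell=\frac{x-1}{x-\omega}.
\]
In each fibre, the zeros and poles of these functions are simple and lie in $\Gm$. So the $\Gamma_i$ are smooth projective curves over $V$, totally ramified over these branch points and \'etale elsewhere.

Choose a smooth projective toric compactification $T$ of $\Gm^d$ over $\Lambda$ on which the characters $x_1,\dots,x_d$ and $x_1\cdots x_d$ extend to maps to $\mathbb P^1$. Put $x_0=x_1\cdots x_d/q$. Using $(x_0,\dots,x_d)$, define
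\[
\mathcal X=T_V\times_{(\mathbb P^1_V)^{d+1}}(\Gamma_0\times_V\dots\times_V\Gamma_d).
\]

\begin{lemma}
The map $\mathcal X\to V$ is smooth and projective of relative dimension $d$.
\end{lemma}

\begin{proof}
The scheme $\mathcal X$ is finite flat over $T_V$, so only smoothness is in question. At a given point of $T_V$, let $\Xi$ be the set of $i$ for which $x_i$ is a branch point of $\Gamma_i$. If $\Xi$ contained every index, then $(qx_0)^\ell=1$, which is excluded because $h$ is invertible. So the $x_i$ with $i\in\Xi$ are, up to the unit $q$, part of a basis of the character lattice. The torus-invariant open set on which they are invertible is then the product of $\Gm^\Xi$ and a smooth $V$-scheme. Above our point, $\mathcal X$ is therefore smooth over $\prod_{i\in\Xi}\Gamma_i$.
\end{proof}

Let $\LL$ be the local system on $V[1/p]$ with stalks $(H^d_\et(\mathcal X_{t,q},\Z_p)/\text{torsion})/p^n$. By Abhyankar's lemma there is an integer $M\ge1$ such that, after the substitution $q=q_1^M$, it extends to
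\[
\Spec\overline\Q[t,q_1,1/h(t,q_1^M)].
\]
Let $\LL_0$ be the restriction of this extension to the divisor $q_1=0$, which is the curve $U=\Gm\setminus\mu_\ell$. The monodromy of $\LL_0$ along a loop $\gamma$ in $U(\mathbb C)$ is that of $\LL$ along $\gamma\times\{q\}$, for all small $q>0$. By Poincar\'e duality we may compute it on $d$-cycles.

\subsection{Intersection numbers}

The following cycles are a variant of Pham's joins \cite{Pham}. Fix $t\in U(\mathbb C)$ and a small $q>0$. Cut $\mathbb P^1(\mathbb C)$ along the segments $[\beta,\lambda\beta]$ for $\beta\in\mu_\ell\cup\{t\}$. Over the complement, $\Gamma_0$ falls into $\ell$ sheets, which we number according to the value of $y$ at infinity. For $i\ge1$, number the $\ell$ sheets of $\Gamma_i$ over the disc $|x|<1$.

Call a path $\alpha:[0,1]\to\{0<|x|<1/q\}$ \emph{admissible} if its end points lie in $\mu_\ell\cup\{t\}$ and its interior avoids the cuts. We always equip it with a continuous branch $\log\alpha$. Let $\Sigma=\{a\in\mathbb R_{\ge0}^d:\sum a_i=1\}$. For $\varepsilon\in\{0,1\}$, put
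\[
L=\log q+\log\alpha-2\pi\sqrt{-1}\,\varepsilon d/\ell,
\]
and map $[0,1]\times\Sigma$ to $(\mathbb C^\times)^d$ by $x_i=\omega^\varepsilon\exp(a_iL)$. Along this map $x_0=\alpha$. For $i\ge1$ we have $|x_i|<1$ unless $a_i=0$, in which case $x_i$ is the branch point $\omega^\varepsilon$.

A choice of one sheet of each of $\Gamma_0,\dots,\Gamma_d$ thus lifts the map continuously to $\mathcal X_{t,q}(\mathbb C)$. Let $Z_\varepsilon(\alpha)$ be the sum of the $2^{d+1}$ lifts that use only the sheets numbered $1$ and $2+\varepsilon$, with a factor $-1$ for each use of the latter. On each face of $[0,1]\times\Sigma$, some $x_i$ is a branch point, and the lifts that differ only in the $i$-th sheet cancel. So $Z_\varepsilon(\alpha)$ is a $d$-cycle.

Let $\alpha'$ be the shorter arc of the unit circle from $1$ to $\omega$, with $\log\alpha'$ starting at $0$. We assume that $t$ does not lie on it. Consider the integer-valued polynomial
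\[
H(j)=\binom{j+d-1}{d-1}.
\]

\begin{lemma}\label{lem:intersection}
Let $\alpha$ be an admissible path from $\omega^2$ to $t$. With a sign independent of $\alpha$,
\[
Z_0(\alpha)\cdot Z_1(\alpha')=\pm\sum_{j\in\Z}H(j)\,\big(\log\alpha\big)\cdot\big(\log\alpha'+2\pi\sqrt{-1}\,j\big),
\]
where the dots on the right denote intersection numbers of paths in $\mathbb C$.
\end{lemma}

\begin{proof}
We may assume that $\alpha$ is smooth and transverse to $\alpha'$. A common point of the two cycles lies over a crossing of $\alpha$ and $\alpha'$, say with $\log\alpha-\log\alpha'=2\pi\sqrt{-1}\,j$. The two values $L,L'$ there have the same negative real part, and
\[
L-L'=2\pi\sqrt{-1}\,(j+d/\ell).
\]
Comparing the $|x_i|$ shows that the two points of $\Sigma$ agree; call this point $a$. The remaining conditions are $a_i(j+d/\ell)\in\frac1\ell+\Z$ for all $i$. In particular all $a_i$ are positive. So $\mathcal X_{t,q}\to T$ is \'etale at the point, and only the lifts to the sheets $(1,\dots,1)$ meet there.

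The solutions are
\[
a_i=\frac{j_i+1/\ell}{j+d/\ell},
\]
where the $j_i$ are integers with sum $j$ that are either all $\ge0$ or all $\le-1$. There are $H(j)$ solutions if $j\ge0$. There are $\binom{-j-1}{d-1}=(-1)^{d-1}H(j)$ solutions if $j\le-d$. Otherwise there are none, and $H(j)=0$.

It remains to find the signs. In logarithmic coordinates, the tangent space to the fibre of $x_0$ is $\Pi\otimes_{\mathbb R}\mathbb C$, where $\Pi=\{\sum a_i=0\}\subset\mathbb R^d$. The two simplices have tangent spaces $L\Pi$ and $L'\Pi$. These are transverse. The orientation of the basis $(L,L')$ of $\mathbb C$ is determined by the sign of $j+d/\ell$. So, up to a fixed sign, the local intersection number is the sign of the crossing times $\mathrm{sign}(j+d/\ell)^{d-1}$. This gives the formula.
\end{proof}

\subsection{The polylogarithm}

Put $\zeta=\exp(2\pi\sqrt{-1}/p^N)$ and $\omega_1=\exp(2\pi\sqrt{-1}/(\ell p^N))$. Let $U_N\to U$ be the cover $t=u^{p^N}$. Define
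\[
G(x)=\sum_{j=0}^{p^N-1}H(j)x^j,\qquad f(u)=\prod_{j=0}^{p^N-1}\Big(\frac{u-\zeta^j}{u-\zeta^j\omega_1}\Big)^{H(j)} .
\]
Then $f$ is a unit on $U_N$. Products of this shape describe \'etale polylogarithms \cite{Deligne,NW}.

\begin{lemma}\label{lem:G}
The function $H$ modulo $p^n$ has period $p^N$ on $\Z$. If $\eta$ is a root of unity of order $p^{s'+1}$, then $v(G(\eta))=n+\frac1{p-1}-\nu$.
\end{lemma}

\begin{proof}
For $d=1$ we have $H=1$, $\eta=1$, $G(1)=p^{n-1}$ and $\nu=\frac p{p-1}$, so the lemma holds. Let $d\ge2$. For $0<j\le p^N$ one has $v\big(\binom{p^N}j\big)=N-v(j)$, which is at least $n$ unless $p^{s'+1}$ divides $j$. Since $\sum_{j\ge0}H(j)x^j=(1-x)^{-d}$, it follows that
\[
(1-x^{p^N})\sum_{j\ge0}H(j)x^j\equiv\pm\sum_{i=1}^{p^{n-1}}\binom{p^N}{ip^{s'+1}}(x-1)^{ip^{s'+1}-d}\pmod{p^n}.
\]
The right side is a polynomial of degree less than $p^N$. This proves periodicity for $j\ge0$, and hence for all $j$ by $p$-adic continuity. It also shows that the right side is congruent to $G$.

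At $x=\eta$, the $i$-th term has valuation $n-1-v(i)+\frac{ip}{p-1}-\nu$. The minimum is attained only at $i=1$. It equals $n+\frac1{p-1}-\nu$, which is less than $n$.
\end{proof}

\begin{proposition}\label{prop:root}
Let $W\to U_N$ be the connected Galois cover over $\overline\Q$ defined by the kernel of the monodromy of $\LL_0|_{U_N}$. Then $f$ has a $p^n$-th root on $W$.
\end{proposition}

\begin{proof}
Let $\tilde\gamma$ be a smooth loop in $U_N(\mathbb C)$, based off the unit circle, along which $\LL_0$ has trivial monodromy. We must show that $\frac1{2\pi\sqrt{-1}}\int_{\tilde\gamma}df/f$ is divisible by $p^n$.

Let $\gamma$ be the image of $\tilde\gamma$ in $U(\mathbb C)$, and let $t$ be its base point. Choose a path $\alpha$ from $\omega^2$ to $t$ that is admissible for all small $q$. Choose $\log\alpha$ so that $\exp(p^{-N}\log\alpha)$ ends at the base point of $\tilde\gamma$. There is a compactly supported isotopy $(\psi_r)_{0\le r\le1}$ of $U(\mathbb C)$, starting at the identity, such that $\psi_r$ is multiplication by $\gamma(r)/t$ on a fixed neighbourhood of $t$. For small $q$, the path $\psi_r\alpha$ is admissible for the parameter $\gamma(r)$, and the cycles $Z_0(\psi_r\alpha)$ vary continuously. So monodromy along $\gamma$ carries $Z_0(\alpha)$ to $Z_0(\psi_1\alpha)$. By our assumption on $\tilde\gamma$,
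\[
\big(Z_0(\psi_1\alpha)-Z_0(\alpha)\big)\cdot Z_1(\alpha')\equiv0\pmod{p^n}.
\]

In $\mathbb C^\times\setminus\{1,\omega\}$, the path $\psi_1\alpha$ is homotopic with fixed end points to $\alpha$ followed by $\gamma$. By Lemma~\ref{lem:intersection} and the periodicity of $H$, the congruence becomes
\[
\sum_{j=0}^{p^N-1}H(j)\,(\tilde\gamma\cdot\alpha'_j)\equiv0\pmod{p^n},
\]
where $\alpha'_j$ is the lift of $\alpha'$ that runs from $u=\zeta^j$ to $u=\zeta^j\omega_1$. Up to a fixed sign, $\tilde\gamma\cdot\alpha'_j$ is the difference of the winding numbers of $\tilde\gamma$ about these two points. So the sum is the required integral, up to sign.
\end{proof}

\section{Optimality of the bound}\label{sec:sharp}

Assume $m\le e\,b(n,d)$. We show in turn that $\LL$ is non-constant on a disc of radius $|\varpi^m|$ in the boundary, on such a disc in the locus of good reduction, and between two points of this disc.

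\begin{lemma}\label{lem:disc}
There is a root of unity $t_0$ of order prime to $p$, with $t_0^\ell\ne1$, such that $\LL_0$ is not constant on the closed disc $v(t-t_0)\ge b(n,d)$ over $C$.
\end{lemma}

\begin{proof}
Expanding at $u=0$ gives
\[
u\,\frac{f'}f=-\sum_{i\ge1}G(\zeta^{-i})(1-\omega_1^{-i})u^i .
\]
For $i=p^{n-1}$, the root of unity $\zeta^{-i}$ has order $p^{s'+1}$, and $1-\omega_1^{-i}$ is a unit. By Lemma~\ref{lem:G}, the Gauss valuation $\kappa$ of $f'/f$ therefore satisfies $\kappa\le n+\frac1{p-1}-\nu$.

The poles of $f'/f$ reduce to $\ell$-th roots of unity. Avoiding finitely many residue classes, choose a root of unity $u_0$ of order prime to $p$, with $u_0^\ell\ne1$ and $v((f'/f)(u_0))=\kappa$. All Taylor coefficients of $f'/f$ at $u_0$ have valuation at least $\kappa$. Take $\varrho\in C$ with $v(\varrho)=n+\frac1{p-1}-\kappa\ge\nu$, and write
\[
p^{-n}\log\frac{f(u_0+\varrho Y)}{f(u_0)}=\sum_{j\ge1}c_jY^j .
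\]
Then $v(c_1)=\frac1{p-1}$ and $v(c_j)\ge\frac1{p-1}+(j-1)\nu-v(j)$. For $j\ge2$ this exceeds $\frac1{p-1}$, and it tends to infinity. Hence $\exp(\sum_{j\ge2}c_jY^j)$ is a unit of $C\langle Y\rangle$. On the other hand $\exp(c_1Y)\notin C\langle Y\rangle$, because its coefficients in $p$-power degrees all have valuation $\frac1{p-1}$. So $f$ has no $p^n$-th root on the disc $v(u-u_0)\ge\nu$.

By Proposition~\ref{prop:root}, $W$ has no section over this disc, so $\LL_0$ is not constant on it. Since $\nu>\frac1{p-1}$, the disc maps into $v(t-t_0)\ge N+\nu=b(n,d)$, where $t_0=u_0^{p^N}$.
\end{proof}

After a finite unramified extension we may assume that $\omega,t_0\in K$. Let $F_0\subset F$ be the completions of $K(q)\subset K(q,Y)$ for the Gauss norm. Since $h(t_0,0)$ is a unit, we obtain two points
\[
x=(t_0,\,q),\qquad x'=(t_0+\varpi^mY,\,q)
\]
of $V(\calO_F)$, which agree modulo $\varpi^m$.

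\begin{proposition}\label{prop:gauss}
The group $G_{F\overline F_0}$ acts nontrivially on the stalk of $\LL$ at $x'$.
\end{proposition}

\begin{proof}
Throughout we substitute $t=t_0+\varpi^mY$. The first step is a form of Dwork's transfer principle.

\smallskip
\emph{From the boundary to the generic disc.} Let $R=C\langle q_1,1/h(t_0,q_1^M)\rangle$. Its spectral norm is the Gauss norm, and $q_1=0$ is one of its points. Let $\Omega\supset F_0$ be a completed algebraic closure of its fraction field. We claim that $\LL$ is not constant on $\Spec\Omega\langle Y\rangle$.

The function $h(t,q_1^M)$ is a unit in $R\langle Y\rangle$. So the extension of $\LL$ pulls back to $\Spec R\langle Y\rangle$. Let $R'$ be the finite \'etale $R\langle Y\rangle$-algebra that represents its trivializations, and put $R_0=R'/Y$. By \'etaleness, the projection lifts uniquely to a map of $R\langle Y\rangle$-algebras
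\[
\beta:R'\to R_0[[Y]] .
\]
Suppose that the claim fails. Then, for each of the finitely many $R$-algebra maps $\chi:R_0\to\Omega$, the map $\chi\circ\beta$ takes values in $\Omega\langle Y\rangle$. The spectral norm of $R_0$ is $\max_\chi|\chi(-)|$, since both are computed from the characteristic polynomial over $R$. It defines the topology of $R_0$, which is reduced \cite[\S\S 6.2.2, 6.2.4]{BGR}. Hence $\beta$ takes values in $R_0\langle Y\rangle$. Evaluating at a point of $R_0$ above $q_1=0$ trivializes $\LL_0$ on the disc $v(t-t_0)\ge m/e$. This contradicts Lemma~\ref{lem:disc}.

\smallskip
\emph{From the disc to its Gauss point.} If the proposition fails, then $\LL_{x'}$ is trivial over $FF_1$ for some finite extension $F_1\subset\Omega$ of $F_0$. The ring $\calO_{F_1}\langle Y\rangle$ is regular, and $FF_1$ is the fraction field of its completed local ring at the generic point of the special fibre. By purity of the branch locus, $\LL$ extends to $\Spec\calO_{F_1}\langle Y\rangle$. On the special fibre, which is an affine line, the extension is generically constant and hence constant. By completeness it is constant on $\Spec\calO_{F_1}\langle Y\rangle$. This contradicts the first step.
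\end{proof}

The residue field $k_F=k(u_1,u_2)$ of $F$ is imperfect; here $u_1,u_2$ are the classes of $q,Y$. To repair this we use a truncated form of Borger's generic residual perfection, together with his argument \cite[\S 2]{Borger}. For a perfect $k$-algebra $R$, write $\calO(R)=W(R)\otimes_{W(k)}\calO_K$. Let $k'$ be the perfection of $k_F(v_1,v_2)$, for new variables $v_1,v_2$, and put $K'=\calO(k')[1/p]$. Embed $F$ in $K'$ by
\[
q\mapsto[u_1]+\varpi[v_1],\qquad Y\mapsto[u_2]+\varpi[v_2].
\]

\begin{lemma}\label{lem:borger}
The map $G_{K'}\to G_F$ is surjective.
\end{lemma}

\begin{proof}
Otherwise $K'$ contains a nontrivial finite extension $F'$ of $F$. Its ramification index is $1$, so its residue field is larger than $k_F$. This residue field lies in the algebraic closure of $k_F$ in $k'$, which is the perfection $k_F^{\mathrm{perf}}$. So there are $g\in\calO_K[q,Y]_{(\varpi)}$ and $y,y'\in\calO_{F'}$ with
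\[
g=y^p+\varpi y',\qquad\overline g\notin k_F^p .
\]
Modulo $\varpi^2$, the right side equals $[\overline y]^p+\varpi[\overline y{}']$, which lies in $\calO(k_F^{\mathrm{perf}})$. The left side equals $g([u_1],[u_2])+\varpi[v_1\partial_1\overline g+v_2\partial_2\overline g]$ modulo $\varpi^2$. Hence $v_1\partial_1\overline g+v_2\partial_2\overline g\in k_F^{\mathrm{perf}}$. This forces $d\overline g=0$, so $\overline g\in k_F^p$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $\fX$ and $\fX'$ be the fibres of $\mathcal X$ at $x,x'\in V(\calO_{K'})$. They satisfy (1). By Proposition~\ref{prop:gauss} and Lemma~\ref{lem:borger}, some $g\in G_{K'}$ fixes $\overline F_0$ and acts nontrivially on $\LL_{x'}$. It fixes $K_\infty\subset\overline F_0$. It acts trivially on the \'etale cohomology of $\fX$, because $x$ is defined over $F_0$. It acts nontrivially on $H^d_\et(-,\Z/p^n)$ of $\fX'$, which has $\LL_{x'}$ as a subquotient. This proves (2).

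By \cite[Theorem 1.2]{BMS2}, the Breuil--Kisin module $H^d(R\Gamma_\fS(-)/p^n)$ determines $H^d_\et(-,\Z/p^n)$ with its $G_{K'K_\infty}$-action: one extends scalars to $A_{\inf}[1/\mu]$ and takes Frobenius invariants. So (2) implies (3).

\smallskip
\emph{Finite residue fields.} Assume now that $k$ is finite. We specialize the example. Let $c_0$ be the order of the image of $G_{K'}$ acting on the sum of the two groups in (2). There is a $u>0$ such that the upper ramification group $G_K^u$ acts trivially on every Galois extension of degree at most $c_0$ of every finite unramified extension $K''$ of $K$. The extension $K_\infty/K$ is arithmetically profinite in the sense of \cite{Wintenberger}. So $G_K^uG_{K_\infty}$ is open, and it contains $G_{K_a}$ for some $K_a=K(\varpi^{1/p^a})$. Consequently $G_{K''K_\infty}$ and $G_{K''K_a}$ have the same image in every quotient of $G_{K''}$ of order at most $c_0$.

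Let $L/K'$ be a finite Galois extension that contains $K_a$ and trivializes both representations. Let $\mathcal G$ be its Galois group and $\mathcal G_0$ its inertia group. Write $k'$ as the union of the perfections $R$ of the rings obtained from $k[u_1,u_2,v_1,v_2]$ by inverting one nonzero element. The union of the rings $\calO(R)$ is a henselian discrete valuation ring with completion $\calO_{K'}$. So for large $R$, the points $x,x'$ lie in $V(\calO(R))$, and $L$ spreads out to a $\mathcal G$-torsor over $\calO(R)[1/p]$ that contains $K_a$ and trivializes both local systems. By Krasner's lemma, we may assume that this torsor is obtained from $\calO(R_1)[1/p]$ by adjoining a root of an Eisenstein polynomial, where $R\to R_1$ is a connected \'etale $\mathcal G/\mathcal G_0$-torsor.

A closed point of $\Spec R$ gives a finite unramified extension $K''/K$ and two points of $V(\calO_{K''})$ that agree modulo $\varpi^m$. The Eisenstein polynomial stays irreducible under specialization. So the image of $G_{K''}$ in $\mathcal G$ is the full stabilizer of a point of $\Spec R_1$ above the given one. By the Chebotarev theorem for varieties over finite fields, we can choose these points so that the stabilizer contains the image of $g$. An element of $G_{K''}$ with this image lies in $G_{K''K_a}$. By the choice of $a$, some element of $G_{K''K_\infty}$ acts in the same way on both cohomology groups, that is, trivially on one and nontrivially on the other. Thus the theorem holds over $K''$.
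\end{proof}

\end{document}
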